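\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\Ell}{\mathscr{E}_R(2k,n)}
\newcommand{\Ep}{\mathscr{E}^+(2k,n)}
\newcommand{\gop}{\gamma_{\mathrm{op}}}
\newcommand{\Hd}{\mathcal{H}^d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Rectifiability and removable singularities for elliptic partial differential operators with real constant coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Throughout the paper $n$, $k$ and $d$ are integers with
\[
n\ge 2\,,\qquad k\ge 1\,,\qquad d\equiv n-1\,.
\]
To a real coefficient vector $\ba=(a_\alpha)_{|\alpha|\le 2k}$ we associate
\[
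\bL[\ba]\equiv\sum_{|\alpha|\le 2k}a_\alpha\partial^\alpha,\qquad
\bL_0[\ba]\equiv\sum_{|\alpha|=2k}a_\alpha\partial^\alpha,\qquad
P_0[\ba](\xi)\equiv\sum_{|\alpha|=2k}a_\alpha\xi^\alpha .
\]
We write $\Ell$ for the set of those $\ba$ for which $P_0[\ba]$ has no zero on the unit sphere of $\R^n$, and $\Ep$ for the convex half of it on which $P_0[\ba]$ is positive. Dalla Riva \cite{DR} constructed fundamental solutions $S(\ba,\cdot)$ of $\bL[\ba]$ which are jointly real analytic in the coefficients and in the space variable. He studied the corresponding single layer potentials on boundaries of Schauder class, with a view to perturbing both the operator and the boundary.

Our purpose is to find out how rough the support of such a potential may be. The derivatives of order $2k-1$ of the potential of a measure $f\mu$ are the singular integrals
\begin{equation}\label{sio}
f\mapsto\int\partial^\beta S(\ba,\cdot-y)f(y)\,d\mu(y)\,,\qquad|\beta|=2k-1\,,
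\end{equation}
and we consider two problems about them.
\begin{itemize}
\item \emph{The David--Semmes problem.} Let $\mu$ be the $d$-dimensional measure on an Ahlfors regular set $\Sigma$. If the operators \eqref{sio} are bounded on $L^2(\mu)$, must $\Sigma$ be uniformly rectifiable?
\item \emph{The Painlev\'e problem.} Which compact sets are removable for the solutions of $\bL[\ba]U=0$ with bounded derivatives of order $2k-1$? Among the sets of finite $d$-dimensional measure, are they the purely unrectifiable ones, as in Vitushkin's conjecture?
\end{itemize}
Both problems are solved for the Laplace operator. We show that the same answers hold for every elliptic operator after almost any rotation of the set. With no rotation at all, they hold for every high power of every elliptic operator.

More precisely, let $\ba\in\Ell$ be arbitrary. By Theorem \ref{DS} below, if $\Sigma$ is Ahlfors regular and not uniformly rectifiable, then the operators \eqref{sio} fail to be bounded on $g\Sigma$ for all $g$ outside a proper analytic subset of $SO(n)$. By Theorem \ref{Vit}, a compact set $E$ of finite $d$-dimensional measure is purely unrectifiable if and only if $gE$ is removable for almost every rotation $g$. Both statements remain true if one varies the coefficients instead of rotating the set. Theorem \ref{analytic} then gives the exact range, among Ahlfors regular sets, of the $L^2$ perturbation theory of the single layer potential. Namely, the operators \eqref{sio} depend real analytically on the coefficients and on bi-Lipschitz deformations of $\Sigma$ if and only if $\Sigma$ is uniformly rectifiable.

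In Theorem \ref{class} we exhibit an open class $\mathscr G$ of operators for which there are no exceptions. If $\Lambda$ is the ratio of the maximum to the minimum of $|P_0[\ba]|$ on the unit sphere, then $\mathscr G$ contains
\[
\bL[\ba]^m\qquad\text{for all }m\ge C(n,k)\,\Lambda\log(2\Lambda)\,.
\]
For operators in $\mathscr G$ the David--Semmes problem has a positive answer, and Theorem \ref{Pain} solves the Painlev\'e problem for all compact sets. On the way we prove that the relevant capacity is semiadditive for every elliptic operator (Theorem \ref{semi}). We do not prove that the exceptional rotations are absent for operators outside $\mathscr G$. For such an operator and a prescribed position of the set, the two problems are not settled here.

For the Laplace operator in the plane, the solutions are due to Mattila, Melnikov and Verdera \cite{MMV}, David and Mattila \cite{DM}, and Tolsa \cite{To03}. In $\R^n$ they are due to Volberg \cite{Vo}, Nazarov, Tolsa and Volberg \cite{NToV1,NToV2}, and D\k{a}browski and Tolsa \cite{DT}; see the survey \cite{To26}. Prat, Puliatti and Tolsa \cite{PPT} treat real second order operators with H\"older coefficients, and the preprint \cite{OAI} treats the Riesz kernel in higher codimension. These results reach an operator of higher order when $P_0[\ba]$ has a real quadratic factor, which for $n\ge3$ and $k\ge2$ happens only on a set of coefficients of measure zero. We know of no earlier characterization for the other operators. The conclusions are not formal properties of odd kernels, as an example of Jaye and Nazarov \cite{JN} shows.

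Our proofs rest on the theorems of D\k{a}browski and Tolsa \cite{DT} and Girela-Sarri\'on \cite{GS}, which bound every smooth odd singular integral by the Riesz transform. We obtain bounds in the opposite direction by approximating the Riesz kernel with derivatives of fundamental solutions and absorbing the error. The approximation comes from the real analyticity proved in \cite{DR}, or from an algebraic identity in the case of powers. Perturbations of particular planar kernels were compared with the Cauchy kernel, by other means, by Chunaev, Mateu and Tolsa \cite{CMT}. Our proof of semiadditivity adapts the induction of Tolsa \cite{To03} and Volberg \cite{Vo}. The proof of analytic dependence uses complexification in the manner of Calder\'on. For second order operators in Schauder spaces, such dependence was proved by Dalla Riva and Lanza de Cristoforis \cite{DL}.

Section \ref{sec:not} contains the notation and the theorems which we quote. Section \ref{sec:ker} concerns the principal part of the kernels in \eqref{sio}. In Section \ref{sec:det} we compare these kernels with the Riesz kernel and introduce $\mathscr G$. Section \ref{sec:cap}, the most technical one, deals with the capacity. Removable sets are characterized in Section \ref{sec:rem}, and Section \ref{sec:sl} returns to the single layer potential.

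\section{Notation and known results}\label{sec:not}

We denote by $B(x,r)$ an open ball, by $\Hd$ the $d$-dimensional Hausdorff measure, and by $\|\nu\|$ the total variation of a measure $\nu$. Cubes have sides parallel to the axes, and $cQ$ is the cube concentric with $Q$ and $c$ times as large. We write $A\approx B$ if the ratio lies between two positive constants. The set $\mathscr M$ consists of the positive Radon measures $\mu$ on $\R^n$ with compact support and
\[
\Theta(\mu)\equiv\sup_{x,r}r^{-d}\mu(B(x,r))<\infty\,.
\]
For a finite measure $\nu$ we set
\[
M\nu(x)\equiv\sup_{r>0}\int\frac{r\,d|\nu|(y)}{(r+|x-y|)^{n}}\,.
\]
Summation over dyadic annuli gives $M\nu(x)\approx\sup_r r^{-d}|\nu|(B(x,r))$. In particular,
\begin{equation}\label{schur}
M\mu\le C\,\Theta(\mu)\qquad\forall\mu\in\mathscr M\,.
\end{equation}

Let $\mathscr K$ be the Banach space of the real odd $C^2$ functions on $\R^n\setminus\{0\}$ which are homogeneous of degree $-d$, with the norm $\|K\|\equiv\max_{|\alpha|\le2}\sup_{|x|=1}|\partial^\alpha K(x)|$. For $K\in\mathscr K$ we put
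\[
T_\varepsilon\nu(x)\equiv\int_{|x-y|>\varepsilon}K(x-y)\,d\nu(y)\,,\qquad T_*\nu\equiv\sup_{\varepsilon>0}|T_\varepsilon\nu|\,.
\]
We denote by $\|K\|_{\mu,\varepsilon}$ the norm of $f\mapsto T_\varepsilon(f\mu)$ on $L^2(\mu)$, and we set $\|K\|_\mu\equiv\sup_\varepsilon\|K\|_{\mu,\varepsilon}$. This is a seminorm in $K$ with values in $[0,\infty]$, and $\|K\|_{\mu'}\le c\|K\|_\mu$ if $\mu'\le c\mu$. A \emph{family} is a finite tuple of elements of $\mathscr K$. Norms and absolute values of tuples are maxima over the components. The Riesz family is $R(x)\equiv x/|x|^n$.

A compact set $\Sigma$ of positive diameter is \emph{Ahlfors regular} if $\Hd(\Sigma\cap B(x,r))\approx r^d$ for $x\in\Sigma$ and $r\le\diam\Sigma$. It is \emph{uniformly rectifiable} if, moreover, a fixed proportion of each such $\Sigma\cap B(x,r)$ lies in the image of a ball of radius $r$ in $\R^d$ under a map with a fixed Lipschitz constant (cf.~\cite{DS}). A set is \emph{purely unrectifiable} if it meets each Lipschitz graph in an $\Hd$-null set. For $\mu\in\mathscr M$ we define
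\begin{align*}
\beta_\mu(x,r)^2&\equiv\inf_\Pi\ r^{-d-2}\int_{B(x,r)}\dist(y,\Pi)^2\,d\mu(y)\,,\\
J(\mu)^2&\equiv\sup_B\frac1{\mu(B)}\int_B\int_0^{r(B)}\beta_\mu(x,r)^2\,\frac{\mu(B(x,r))}{r^d}\,\frac{dr}r\,d\mu(x)\,,
\end{align*}
where $\Pi$ runs over the hyperplanes and $B$ over the balls of positive measure, of radius $r(B)$.

We quote four theorems. In the first, the two inequalities are due to D\k{a}browski and Tolsa \cite{DT} and to Girela-Sarri\'on \cite{GS}, respectively. The linear form of the bounds follows from the normalized statements, since every term is homogeneous of degree one in $\mu$.

\begin{thm}\label{DTG}
For all $\mu\in\mathscr M$ and $K\in\mathscr K$ one has
\[
J(\mu)\le C(n)\bigl(\|R\|_\mu+\Theta(\mu)\bigr)\,,\qquad\|K\|_\mu\le C(n)\|K\|\bigl(J(\mu)+\Theta(\mu)\bigr)\,.
\]
In particular, there is a constant $c_n\ge1$ such that
\begin{equation}\label{linear}
\|K\|_\mu\le c_n\|K\|\bigl(\|R\|_\mu+\Theta(\mu)\bigr)\,.
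\end{equation}
\end{thm}

The second is due to Nazarov, Tolsa and Volberg \cite{NToV1,NToV2}, except for the `if' part of (i), for which see \cite{DS}.

\begin{thm}\label{NTV}
Let $E$ be a bounded Borel set with $0<\Hd(E)<\infty$, and let $\mu=\Hd|_E$.
\begin{enumerate}
\item[(i)] If $E$ is Ahlfors regular, then $\|R\|_\mu<\infty$ if and only if $E$ is uniformly rectifiable.
\item[(ii)] If $E$ is purely unrectifiable, then $\|R\|_\mu=\infty$.
\end{enumerate}
\end{thm}

The third is the weak type estimate of non-doubling Calder\'on--Zygmund theory (cf.~\cite[Chapter 2]{To14}).

\begin{thm}\label{weak}
Let $K\in\mathscr K$, $\mu\in\mathscr M$ and $\|K\|_\mu+\Theta(\mu)\le1$. Then $\mu\{T_*\nu+M\nu>t\}\le C\|\nu\|/t$ for every finite real measure $\nu$ and every $t>0$, where $C$ depends only on $n$ and $\|K\|$.
\end{thm}

The last is the $Tb$ theorem of Nazarov, Treil and Volberg \cite{NTrV}. For general antisymmetric kernels see \cite{Vo} and \cite{MMT}.

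\begin{thm}\label{Tb}
Let $A>1$ and let $K\in\mathscr K$, $\|K\|\le A$. Let $\mu$ be a finite positive measure with compact support, and let $\nu=b\mu$ with $|b|\le A$. Assume that a Borel set $H$ has the following properties.
\begin{enumerate}
\item[(a)] $H$ contains every ball $B(x,r)$ with $\mu(B(x,r))>Ar^d$.
\item[(b)] $\int_{\R^n\setminus H}T_*\nu\,d\mu\le A\|\mu\|$.
\item[(c)] For each translate $\mathscr D$ of the dyadic lattice, the union $N_{\mathscr D}$ of the cubes $I\in\mathscr D$ with $|\nu(I)|<\mu(I)/A$ satisfies $\mu(H\cup N_{\mathscr D})\le(1-1/A)\|\mu\|$.
\end{enumerate}
Then there is a Borel set $G\subseteq\R^n\setminus H$ such that $\mu(G)\ge\|\mu\|/C$ and $\|K\|_{\mu|_G}+\Theta(\mu|_G)\le C$, where $C$ depends only on $n$ and $A$.
\end{thm}

Theorem \ref{Tb} also holds for a family $(K_0,\dots,K_{q-1})$, with $C$ depending on $q$ as well. To see this, apply it to the kernels $\sum_jt^jK_j$ for $N$ equally spaced values of $t\in[0,1]$. The resulting constant $C$ does not depend on $N$, and we take $N\ge2qC$. The points which belong to at least $q$ of the $N$ sets so obtained have measure at least $q\|\mu\|/N$. Hence some $q$ of these sets have an intersection of measure at least $2^{-N}q\|\mu\|/N$. On this intersection we recover each $K_j$ by inverting a Vandermonde matrix.

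\section{The kernels $K[\ba]$}\label{sec:ker}

Let $S_0(\ba,\cdot)$ be the fundamental solution of $\bL_0[\ba]$ given by \cite[Theorem 6.3]{DR}. We set
\[
K_\beta[\ba]\equiv\partial^\beta S_0(\ba,\cdot)\,,\qquad K[\ba]\equiv(K_\beta[\ba])_{|\beta|=2k-1}\,.
\]
By \cite[Theorem 6.2 and the proof of Theorem 7.8]{DR}, there are real analytic functions $A_\beta$, $B_\beta$, $C_\beta$, with no singularity at radius $0$, such that
\begin{multline}\label{rem}
\partial^\beta S(\ba,x)-K_\beta[\ba](x)\\
=|x|^{2-n}\Bigl(A_\beta\bigl(\ba,\tfrac x{|x|},|x|\bigr)+\log|x|\,B_\beta\bigl(\ba,\tfrac x{|x|},|x|\bigr)\Bigr)+C_\beta(\ba,x)\,.
\end{multline}
This difference is $O(|x|^{1/2-d})$ on bounded sets, and so are the derivatives of $S(\ba,\cdot)$ of order at most $2k-2$. Such functions have locally bounded convolutions with every $\mu\in\mathscr M$. By the Schur test, the truncations of the operators \eqref{sio} are therefore uniformly bounded on $L^2(\mu)$ if and only if $\|K[\ba]\|_\mu<\infty$.

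We use the Fourier transform $\hat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$. Thus $\hat R(\xi)=-is_n\xi/|\xi|^2$, where $s_n$ is the area of the unit sphere.

\begin{lem}\label{ker}
The function $K_\beta[\ba]$ belongs to $\mathscr K$, and its Fourier transform is $-i\xi^\beta/P_0[\ba](\xi)$. The map $(\ba,g)\mapsto K_\beta[\ba]\circ g$ is real analytic from $\Ell\times SO(n)$ to $\mathscr K$.
\end{lem}
\proof
The function $S_0(\ba,\cdot)$ is the sum of a homogeneous function of degree $2k-n$ and of $\log|x|$ times a homogeneous polynomial of that degree, which may be zero. Since $2k-1>2k-n$, the derivative $K_\beta[\ba]$ is homogeneous of degree $-d$. Its Fourier transform is then homogeneous of degree $-1>-n$, so it is determined by the equation $\bL_0[\ba]K_\beta[\ba]=\partial^\beta\delta_0$. This gives the formula, which shows that $K_\beta[\ba]$ is odd.

By \cite[Theorem 6.3]{DR}, the function $K_\beta[\ba](gx)$ is jointly real analytic in $(\ba,g,x)$ for $x\ne0$. Since the unit sphere is compact, Cauchy's estimates show that its Taylor series in $(\ba,g)$ converges locally in the norm of $\mathscr K$.
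\qed

\begin{lem}\label{mult}
If $K\in\mathscr K$ and $\hat K$ is smooth away from $0$, then
\[
\|K\|\le C(n)\max_{|\alpha|\le n+2}\ \sup_{|\xi|=1}|\partial^\alpha\hat K(\xi)|\,.
\]
\end{lem}
\proof
Let $|\alpha|\le2$, and split $\xi^\alpha\hat K$ with a smooth cut-off function equal to $1$ near $0$. The compactly supported part is integrable. The derivatives of order $n+2$ of the other part are $O(|\xi|^{-n-1})$, and hence integrable. Therefore both inverse transforms obey the stated bound on $|x|=1$.
\qed

\begin{lem}\label{aver}
For each $\ba\in\Ell$, the components of $R$ belong to the closed span in $\mathscr K$ of the kernels $K_\beta[\ba]\circ g$ with $|\beta|=2k-1$ and $g\in SO(n)$.
\end{lem}
\proof
The components of the vector field $W\equiv\nabla\Delta^{k-1}S_0(\ba,\cdot)$ lie in the span of $K[\ba]$, and $\hat W(\xi)=-i\xi|\xi|^{2k-2}/P_0[\ba](\xi)$. The Haar integral $\int_{SO(n)}g^{-1}W(g\,\cdot)\,dg$ converges in $\mathscr K^n$. Its Fourier transform is $-ic\,\xi/|\xi|^2$, where $c$ is the mean of $1/P_0[\ba]$ over the unit sphere. Since $P_0[\ba]$ has constant sign, $c\neq0$. So the integral is a nonzero multiple of $R$.
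\qed

\section{The determining families and the class $\mathscr G$}\label{sec:det}

We call a family $K$ \emph{determining}, with constant $A\ge1$, if
\begin{equation}\label{det}
\|R\|_\mu\le A\bigl(\|K\|_\mu+\Theta(\mu)\bigr)\qquad\forall\mu\in\mathscr M\,.
\end{equation}
The family $R$ is determining. So is any family whose span contains the components of a determining family. We want to show that \eqref{det} survives small perturbations of $K$. Since $\|R\|_\mu$ may be infinite, we first regularize the measure. Let $\phi\ge0$ be a fixed smooth radial function with support in $B(0,1)$ and integral $1$, and put $\phi_\delta\equiv\delta^{-n}\phi(\cdot/\delta)$.

\begin{lem}\label{reg}
Let $K\in\mathscr K$, $\mu\in\mathscr M$ and $\mu_\delta\equiv\phi_\delta*\mu$. Then $\Theta(\mu_\delta)\le\Theta(\mu)$, $\|K\|_{\mu_\delta}<\infty$, and
\begin{align*}
\|K\|_{\mu_\delta}&\le\|K\|_\mu+C(n)\|K\|\Theta(\mu)\,,\\
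\|K\|_\mu&\le\sup_{\delta>0}\|K\|_{\mu_\delta}+C(n)\|K\|\Theta(\mu)\,.
\end{align*}
\end{lem}
\proof
The bound for $\Theta(\mu_\delta)$ holds because $\mu_\delta$ is an average of translates of $\mu$. Let $\varepsilon\ge\delta$, and let $K^{(\varepsilon)}(z)$ equal $K(z)$ for $|z|>\varepsilon$ and $0$ otherwise. The measures $\mu$ and $\mu_\delta$ are the images of $d\mu(x)\,\phi_\delta(s)ds$ under the maps $(x,s)\mapsto x$ and $(x,s)\mapsto x+s$. Hence $\|K\|_{\mu,\varepsilon}$ and $\|K\|_{\mu_\delta,\varepsilon}$ are the norms, on the $L^2$ space of this product measure, of the operators with kernels $K^{(\varepsilon)}(x-y)$ and $K^{(\varepsilon)}(x+s-y-t)$. For $|s|,|t|\le\delta$ one has
\[
|K^{(\varepsilon)}(x+s-y-t)-K^{(\varepsilon)}(x-y)|\le C\|K\|\,\varepsilon\,(\varepsilon+|x-y|)^{-n}\,.
\]
Indeed, if $|x-y|\le4\varepsilon$, then both terms are at most $\|K\|\varepsilon^{-d}$. Otherwise the mean value theorem applies. The Schur test and \eqref{schur} now give
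\[
\bigl|\,\|K\|_{\mu_\delta,\varepsilon}-\|K\|_{\mu,\varepsilon}\bigr|\le C\|K\|\Theta(\mu)\qquad\forall\varepsilon\ge\delta\,.
\]
The density of $\mu_\delta$ is at most $C\Theta(\mu)/\delta$. So the Schur test also gives
\[
\|K\|_{\mu_\delta,\varepsilon}\le\|K\|_{\mu_\delta,\delta}+C\|K\|\Theta(\mu)\qquad\forall\varepsilon<\delta\,.
\]
Finally, $\|K\|_{\mu_\delta,\varepsilon}\le\|K\|\delta^{-d}\|\mu\|$ for $\varepsilon\ge\delta$. The lemma follows from these three estimates.
\qed

\begin{prop}\label{open}
Let $K$ be determining with constant $A$. Then every family $K'$ with $\|K'-K\|\le1/(2Ac_n)$ is determining, with a constant depending only on $n$, $A$ and $\|K\|$.
\end{prop}
\proof
Let $\mu\in\mathscr M$. By \eqref{det} for $\mu_\delta$ and by \eqref{linear} for $K-K'$,
\[
\|R\|_{\mu_\delta}\le A\bigl(\|K'\|_{\mu_\delta}+\Theta(\mu)\bigr)+\tfrac12\bigl(\|R\|_{\mu_\delta}+\Theta(\mu)\bigr)\,.
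\]
The left hand side is finite by Lemma \ref{reg}, so its occurrence on the right can be absorbed. The same lemma then gives $\|R\|_{\mu_\delta}\le2A\|K'\|_\mu+C\Theta(\mu)$ for all $\delta$, and hence a bound of the same form for $\|R\|_\mu$.
\qed

\medskip

We identify an operator with its coefficient vector and define
\[
\mathscr G(2k,n)\equiv\{\ba\in\Ell:\ K[\ba]\text{ is determining}\}\,.
\]
By Theorem \ref{DTG}, the operator norm then has a purely geometric expression:
\begin{equation}\label{geom}
\|K[\ba]\|_\mu+\Theta(\mu)\approx J(\mu)+\Theta(\mu)\qquad\forall\mu\in\mathscr M\,,\ \ba\in\mathscr G(2k,n)\,,
\end{equation}
with constants independent of $\mu$.

\begin{thm}\label{class}
The following statements hold.
\begin{enumerate}
\item[(i)] The set $\mathscr G(2k,n)$ is open and contains $\Delta^k$.
\item[(ii)] There is a constant $C(n,k)$ with the following property. Let $\Lambda\ge1$ and $m\ge C(n,k)\Lambda\log(2\Lambda)$. Let $\ba_1,\dots,\ba_m\in\Ell$ satisfy
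\[
\max_{|\xi|=1}|P_0[\ba_l](\xi)|\le\Lambda\min_{|\xi|=1}|P_0[\ba_l](\xi)|\qquad\forall l\in\{1,\dots,m\}\,.
\]
Then $\bL[\ba_1]\cdots\bL[\ba_m]$ belongs to $\mathscr G(2km,n)$.
\end{enumerate}
\end{thm}
\proof
By Lemma \ref{ker}, the span of the family attached to $\Delta^k$ contains the components of $R$. Openness follows from Lemma \ref{ker} and Proposition \ref{open}.

In (ii) we may assume that each $P_l\equiv P_0[\ba_l]$ has minimum $1$ on the unit sphere. Let $\mathbf b$ be the coefficient vector of the product, so that $P\equiv P_0[\mathbf b]=\prod_lP_l$. There is a real homogeneous polynomial $P'$ of degree $2km-2$ such that
\[
P(\xi)-\prod_{l=1}^m\bigl(P_l(\xi)-|\xi|^{2k}\bigr)=|\xi|^2P'(\xi)\,.
\]
The components of $K'\equiv s_n\nabla P'(\partial)S_0(\mathbf b,\cdot)$ lie in the span of $K[\mathbf b]$. By Lemma \ref{ker}, $\hat K'=-is_n\xi P'/P$, and thus
\[
\hat R(\xi)-\hat K'(\xi)=-is_n\frac{\xi}{|\xi|^2}\prod_{l=1}^m\rho_l(\xi)\,,\qquad\rho_l(\xi)\equiv1-\frac{|\xi|^{2k}}{P_l(\xi)}\,.
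\]
On the unit sphere we have $1\le P_l\le\Lambda$, so the coefficients of $P_l$ are at most $C\Lambda$. Hence $0\le\rho_l\le1-1/\Lambda$ and $|\partial^\alpha\rho_l|\le C\Lambda^{|\alpha|}$ there, for $|\alpha|\le n+2$. Each term of Leibniz's formula leaves at least $m-n-2$ factors undifferentiated. Lemma \ref{mult} therefore gives
\[
\|R-K'\|\le C\,(m\Lambda)^{n+2}e^{-(m-n-2)/\Lambda}\,,
\]
with $C$ depending only on $n$ and $k$. If $C(n,k)$ is large enough, the right hand side is at most $1/(2c_n)$. Then $K'$ is determining by Proposition \ref{open}, and hence so is $K[\mathbf b]$.
\qed

\medskip

We now turn to arbitrary operators. We treat two parametrized families $(K_t)_{t\in X}$ at once:
\begin{equation}\label{fam}
\begin{aligned}
&X=SO(n)\,,&&K_t=K[\ba]\circ t\quad\text{with $\ba\in\Ell$ fixed}\,;\\
&X=\Ep\,,&&K_t=K[t]\,.
\end{aligned}
\end{equation}
A subset of $X$ is \emph{thin} if it is contained in the zero set of a real analytic function on $X$ which is not identically zero. Since $X$ is connected, a thin set has measure zero and Hausdorff dimension at most $\dim X-1$. Its closure is thin as well.

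\begin{prop}\label{finite}
If $G\subseteq X$ is not thin, then there are $t_1,\dots,t_N\in G$ such that the family $(K_{t_1},\dots,K_{t_N})$ is determining.
\end{prop}
\proof
Let a continuous linear functional on $\mathscr K$ annihilate the components of $K_t$ for all $t\in G$. By Lemma \ref{ker}, its values on these components are real analytic functions of $t\in X$. They vanish on $G$, and hence everywhere. So the functional annihilates the components of $R$. In the first case of \eqref{fam} this follows from Lemma \ref{aver}, and in the second from $\Delta^k\in\Ep$. By the Hahn--Banach theorem, there is a family $K'$ with $\|K'-R\|\le1/(2c_n)$ whose components are finite linear combinations of components of the $K_t$, $t\in G$. Proposition \ref{open} completes the proof.
\qed

\begin{thm}\label{generic}
Let $(K_t)_{t\in X}$ be as in \eqref{fam}.
\begin{enumerate}
\item[(i)] Let $\mu\in\mathscr M$. If $J(\mu)<\infty$, then $\|K_t\|_\mu<\infty$ for all $t\in X$. If $J(\mu)=\infty$, then the set of $t$ with $\|K_t\|_\mu<\infty$ is thin.
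\item[(ii)] Let $X=SO(n)$ and $\delta>0$. There is a constant $C$ such that, for each $\mu\in\mathscr M$, the inequality $\|R\|_\mu\le C(\|K_t\|_\mu+\Theta(\mu))$ holds for all $t$ outside a set of Haar measure at most $\delta$.
\end{enumerate}
\end{thm}
\proof
Statement (i) follows from Theorem \ref{DTG} and Proposition \ref{finite}. If (ii) fails, then there are $\mu_j\in\mathscr M$ such that the sets
\[
G_j\equiv\bigl\{t:\ \|R\|_{\mu_j}>j\,(\|K_t\|_{\mu_j}+\Theta(\mu_j))\bigr\}
\]
have closures of measure greater than $\delta$. Along a subsequence, these closures converge in the Hausdorff metric to a compact set $G$. This set has measure at least $\delta$, so it is not thin. Choose $t_1,\dots,t_N\in G$ as in Proposition \ref{finite}, and points $t_{i,j}\in G_j$ tending to $t_i$. By Proposition \ref{open}, the families $(K_{t_{1,j}},\dots,K_{t_{N,j}})$ are determining for large $j$, with a constant independent of $j$. This contradicts the definition of $G_j$.
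\qed

\section{The capacity $\gamma[\ba]$}\label{sec:cap}

In this section $\ba\in\Ell$ is arbitrary and $K\equiv K[\ba]$. Constants depend only on $n$, $k$ and $\ba$. Let $E$ be compact. A real distribution $u$ with support in $E$ is \emph{admissible} for $E$ if $\|K*u\|_{L^\infty}\le1$. We set
\begin{align*}
\gamma[\ba](E)&\equiv\sup\{|\langle u,1\rangle|:\ u\text{ is admissible for }E\}\,,\\
\gamma_+[\ba](E)&\equiv\sup\{\|\mu\|:\ \mu\ge0\text{ is admissible for }E\}\,,\\
\gop[\ba](E)&\equiv\sup\{\|\mu\|:\ \mu\in\mathscr M\text{ is supported in }E,\ \|K\|_\mu+\Theta(\mu)\le1\}\,,
\end{align*}
and we drop $\ba$ from the notation. We shall prove that the three capacities are comparable. By restricting measures one sees that $\gop$ is subadditive. The measure $c\ell^{-1}dx$ shows that $\gop(Q)\ge c\ell^d$ for a cube $Q$ of side $\ell$.

The kernel $K^\varepsilon\equiv K*\phi_\varepsilon$ is odd and continuous, and
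\begin{equation}\label{moll}
|K^\varepsilon(z)|\le\frac C{(\varepsilon+|z|)^{d}}\,,\qquad
|K^\varepsilon(z)-K(z)1_{\{|z|>\varepsilon\}}|\le\frac{C\varepsilon}{(\varepsilon+|z|)^{n}}\,.
\end{equation}
For a tuple $\nu=(\nu_\beta)$ of finite real measures we put $|\nu|\equiv\sum_\beta|\nu_\beta|$, $\|\nu\|\equiv|\nu|(\R^n)$, and
\[
\Phi\nu\equiv\sup_{\varepsilon>0}\Bigl|\sum_\beta K_\beta^\varepsilon*\nu_\beta\Bigr|+M\nu\,.
\]
The function $\Phi\nu$ is lower semicontinuous and is subadditive in $\nu$. By Theorem \ref{weak} and \eqref{moll},
\begin{equation}\label{wt}
\mu\{\Phi\nu\ge t\}\le C_0\|\nu\|/t\qquad\text{if }\|K\|_\mu+\Theta(\mu)\le1\,.
\end{equation}
Consequently, $\gop(F)\le C_0\|\nu\|/t$ for every compact $F\subseteq\{\Phi\nu\ge t\}$.

\begin{lem}\label{loc}
Let $u$ be admissible for $E$, and let $\psi\in C_c^\infty(\R^n)$ be real.
\begin{enumerate}
\item[(i)] One has $|\langle u,\psi\rangle|\le C\|\nabla\psi\|_{L^1}$. In particular, $\gamma(E)\le C(\diam E)^d$.
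\item[(ii)] Let $Q$ be a closed cube of side $\ell$. If $\psi$ is supported in $2Q$ and $|\partial^\alpha\psi|\le\ell^{-|\alpha|}$ for $|\alpha|\le2k$, then $\|K*(\psi u)\|_{L^\infty}\le C$. Hence $|\langle u,\psi\rangle|\le C\gamma(E\cap2Q)$.
\end{enumerate}
\end{lem}
\proof
The derivatives of order $2k-1$ of $U\equiv S_0(\ba,\cdot)*u$ are bounded by $1$. Thus $u=\bL_0[\ba]U$ is the divergence of a bounded field, which gives (i).

For (ii), subtract from $U$ its Taylor polynomial of degree $2k-2$ at the center of $Q$. Then $|\partial^\alpha U|\le C\ell^{2k-1-|\alpha|}$ on $2Q$ for $|\alpha|\le2k-1$. By Leibniz's formula, $\psi u=\bL_0[\ba](\psi U)+f$, where $f$ is supported in $2Q$ and $|f|\le C/\ell$. Therefore $K_\beta*(\psi u)=\partial^\beta(\psi U)+K_\beta*f$, and both terms are bounded by a constant.
\qed

\medskip

The duality argument in the next proof goes back to Davie and \O ksendal (cf.~\cite[Chapter 4]{To14}).

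\begin{lem}\label{plus}
One has $\gamma_+(E)\approx\gop(E)$ for all compact sets $E$.
\end{lem}
\proof
Let $\mu\ge0$ be admissible. Then $\Theta(\mu)\le C$ by Lemma \ref{loc}(i). Since $|K^\varepsilon*\mu|\le1$, estimate \eqref{moll} gives $T_*\mu\le C$ everywhere. Theorem \ref{Tb} with $b=1$ and $H=\emptyset$ yields $\|\mu\|\le C\gop(E)$.

Conversely, let $\mu\ne0$ be a competitor for $\gop(E)$, and let $\varepsilon>0$. Let $\mathscr B$ be the convex set of Borel functions $b$ with $0\le b\le1$ and $\int b\,d\mu\ge\|\mu\|/2$. We claim that $\|K^\varepsilon*(b\mu)\|_{L^\infty}<3C_0$ for some $b\in\mathscr B$. If not, we apply the Hahn--Banach theorem in the space of tuples of continuous functions vanishing at infinity. We obtain a tuple $\nu$ with $\|\nu\|=1$ and
\[
3C_0\le\sum_\beta\int K_\beta^\varepsilon*(b\mu)\,d\nu_\beta\le\int b\,\Phi\nu\,d\mu\qquad\forall b\in\mathscr B\,.
\]
By \eqref{wt}, the indicator function of $\{\Phi\nu<2C_0/\|\mu\|\}$ belongs to $\mathscr B$, and it violates this inequality. This proves the claim. A weak-$*$ limit of these functions as $\varepsilon\to0$ is a function $b\in\mathscr B$ with $\|K*(b\mu)\|_{L^\infty}\le3C_0$. Hence $\|\mu\|\le6C_0\gamma_+(E)$.
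\qed

\medskip

A \emph{grid set} of mesh $s$ is a nonempty finite union of closed cubes of the grid $s\mathbb Z^n$.

\begin{lem}\label{whit}
There is a constant $C_1$ with the following property. For every grid set $E$ of mesh $s$ there are finitely many closed cubes $Q_i$ meeting $E$, with disjoint interiors and sides $\ell_i\ge s$, which satisfy the following conditions.
\begin{enumerate}
\item[(i)] The set $F\equiv\bigcup_iQ_i$ is a neighborhood of $E$. The cubes $10Q_i$ have bounded overlap, and $\ell_i\approx\ell_j$ if $10Q_i$ meets $10Q_j$.
\item[(ii)] If $E_i\subseteq4Q_i$ is the union of the grid cubes of $E$ which meet $2Q_i$, then
\[
\gop(F)\le C_1\gop(E)\,,\qquad\sum_i\gop(E_i)\le C_1\gop(E)\,.
\]
\end{enumerate}
\end{lem}
\proof
Let $E'$ and $E''$ be the closed neighborhoods of $E$ of radii $22\sqrt n\,s$ and $23\sqrt n\,s$. Boundedly many translates of $E$ cover $E''$, so $\gamma_+(E'')\le C\gop(E)$ by Lemma \ref{plus}. If $\mu$ is a probability measure on $E'$, then $K^s*\mu=K*(\phi_s*\mu)$ has sup-norm at least $1/\gamma_+(E'')$. We separate the convex set of these functions from the open ball of that radius, and then take Dirac measures for $\mu$. This gives a tuple $\nu$ such that
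\[
\|\nu\|\le C\gop(E)\,,\qquad\Phi\nu\ge1\ \text{ on }E'\,.
\]
Let $\Omega\equiv\{\Phi\nu>\lambda\}$, where the constant $\lambda\in\,]0,1[$ is chosen below. This set is open. By \eqref{wt}, the cubes contained in it have bounded size. Consider the maximal closed dyadic cubes $Q$ with $\dist(Q,\R^n\setminus\Omega)\ge10\diam Q$, and let $Q_i$ be those which meet $E$. The distance to $\R^n\setminus\Omega$ is at most $22\diam Q_i$ on $Q_i$, and it lies between $5\diam Q_i$ and $27\diam Q_i$ on $10Q_i$. This gives $\ell_i\ge s$ and (i). Since $F\subseteq\Omega$, the first inequality in (ii) follows from \eqref{wt}.

Now let $x\in E_i$, and choose $z\notin\Omega$ with $|x-z|\le C\ell_i$. For $\varepsilon>0$ put $r\equiv\max\{\varepsilon,\ell_i\}$. For all $y$ one has
\[
\bigl|K^\varepsilon(x-y)1_{\{y\notin10Q_i\}}-K^r(z-y)\bigr|+\frac{\varepsilon\,1_{\{y\notin10Q_i\}}}{(\varepsilon+|x-y|)^n}\le\frac{Cr}{(r+|z-y|)^n}\,.
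\]
Indeed, all terms on the left are $O(r^{-d})$, which suffices if $|z-y|\le C'r$. For the other $y$ we use \eqref{moll} and the mean value theorem. It follows that
\[
\Phi(\nu|_{\R^n\setminus10Q_i})(x)\le C\Phi\nu(z)\le C\lambda\,,
\]
with $C$ independent of $\lambda$. We fix $\lambda$ so that $C\lambda\le1/2$. Then $\Phi(\nu|_{10Q_i})\ge1/2$ on $E_i$, and \eqref{wt} gives $\gop(E_i)\le2C_0|\nu|(10Q_i)$. Summation over $i$ completes the proof.
\qed

\begin{lem}\label{main}
In the situation of Lemma \ref{whit}, assume that $\sum_i\gamma(E_i)\le C_1\gamma(E)$. Then $\gamma(E)\le C\gop(F)$.
\end{lem}
\proof
Choose $u$ admissible for $E$ with $\langle u,1\rangle\ge\gamma(E)/2$. By Lemma \ref{whit}(i), there are smooth functions $\psi_i\ge0$ supported in $2Q_i$, with $|\partial^\alpha\psi_i|\le C\ell_i^{-|\alpha|}$ for $|\alpha|\le2k$, whose sum is at most $1$ and equals $1$ near $E$. Put $m_i\equiv\gamma(E_i)$, so that $0<m_i\le C\ell_i^d$. Let $\mu_i$ be the multiple of Lebesgue measure on $Q_i$ with mass $m_i$, and set
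\[
\nu_i\equiv\frac{\langle u,\psi_i\rangle}{m_i}\,\mu_i\,,\qquad\mu\equiv\sum_i\mu_i\,,\qquad\nu\equiv\sum_i\nu_i\,.
\]
By Lemma \ref{loc}(ii), $\nu=b\mu$ with $|b|\le C$. Moreover,
\begin{equation}\label{mass}
C\|\mu\|\ge\nu(\R^n)=\langle u,1\rangle\ge\gamma(E)/2\ge\|\mu\|/(2C_1)\,.
\end{equation}
We prove two further estimates for $\nu$ and then apply Theorem \ref{Tb}.

\emph{Step 1. For every cube $I$ of side $r$ one has $|\nu(I)|\le Cr^d$.} Take a smooth function $\chi$ with $0\le\chi\le1$ and $\|\nabla\chi\|_{L^1}\le Cr^d$, which equals $1$ on $I$ and vanishes at distance greater than $\min\{r,s\}/4$ from $I$. If $3Q_i$ does not meet $\partial I$, then $\chi$ is constant on $2Q_i$, and $\langle u,\chi\psi_i\rangle=\nu_i(I)$. If $3Q_i$ meets $\partial I$, then Lemma \ref{loc}(i) gives
\[
|\langle u,\chi\psi_i\rangle|+|\nu_i(I)|\le C\int\psi_i|\nabla\chi|\,dx+C\min\{r,\ell_i\}^d\,,
\]
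and the last term is at most $C\Hd(\partial I\cap10Q_i)$. Summing over $i$, we get $|\nu(I)-\langle u,\chi\rangle|\le Cr^d$. Finally, $|\langle u,\chi\rangle|\le Cr^d$ by Lemma \ref{loc}(i).

\emph{Step 2. If $z_i$ is the center of $Q_i$, then}
\begin{equation}\label{Tstar}
T_*\nu\le C(1+M\mu+\tau)\,,\qquad\tau(x)\equiv\sum_i\frac{\ell_im_i}{(\ell_i+|x-z_i|)^n}\,.
\end{equation}
The distribution $w_i\equiv\nu_i-\psi_iu$ satisfies $\langle w_i,1\rangle=0$ and $\|K*w_i\|_{L^\infty}\le C$. Let $x\notin3Q_i$ and $h(y)\equiv K(x-y)-K(x-z_i)$. On $2Q_i$ one has $|\partial^\alpha h|\le C\ell_i^{1-|\alpha|}|x-z_i|^{-n}$ for $|\alpha|\le2k$. Lemma \ref{loc}(ii), applied to multiples of the components of $\psi_ih$, gives
\[
|K*w_i(x)|=|\langle w_i,h\rangle|\le C\ell_im_i|x-z_i|^{-n}\,.
\]
Since $\nu=u+\sum_iw_i$ and the cubes $3Q_i$ have bounded overlap, $|K*\nu|\le C(1+\tau)$ almost everywhere. By \eqref{moll},
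\[
|T_\varepsilon\nu|\le C(1+M\mu+\phi_\varepsilon*\tau)\,.
\]
If $\ell_i+|x-z_i|\ge2\varepsilon$, then the $i$-th term of $\phi_\varepsilon*\tau(x)$ is at most $2^n$ times the $i$-th term of $\tau(x)$. Otherwise $Q_i\subseteq B(x,C\varepsilon)$, and the term is at most $m_i\,(\phi_\varepsilon*|\cdot|^{-d})(x-z_i)\le Cm_i\varepsilon^{-d}$. Hence $\phi_\varepsilon*\tau\le C(\tau+M\mu)$, and \eqref{Tstar} follows.

\emph{Step 3. The exceptional set.} Let $A_0$ be a large constant. By the $5r$-covering lemma, there are disjoint balls $B_j=B(x_j,r_j)$ with $\mu(B_j)>A_0r_j^d$, such that $H\equiv\bigcup_jB(x_j,5r_j)$ contains every ball $B(x,r)$ with $\mu(B(x,r))>A_0r^d$. Thus $\sum_jr_j^d\le\|\mu\|/A_0$. Outside $H$ one has $M\mu\le CA_0$, and $\Theta(\mu|_{\R^n\setminus H})\le2^dA_0$. By \eqref{Tstar} and \eqref{schur},
\[
\int_{\R^n\setminus H}T_*\nu\,d\mu\le CA_0\Bigl(\|\mu\|+\sum_im_i\Bigr)\le CA_0\|\mu\|\,.
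\]
Let $\mathscr D$ be a translate of the dyadic lattice. Consider the cubes $I\in\mathscr D$ with $|\nu(I)|<\mu(I)/(8C_1)$. For each $j$, add to them the boundedly many cubes of $\mathscr D$ which have side in $[r_j,2r_j[$ and meet $B(x_j,5r_j)$. Let $Z$ be the union of all these cubes. Any finite union of them is a disjoint union of some of them. By Step 1 and a passage to the limit,
\[
|\nu(Z)|\le\frac{\|\mu\|}{8C_1}+C\sum_jr_j^d\le\frac{\|\mu\|}{4C_1}\,,
\]
provided that $A_0$ is large enough. By \eqref{mass}, $\nu(\R^n\setminus Z)\ge\|\mu\|/(4C_1)$. Since $|b|\le C$, it follows that $\mu(\R^n\setminus Z)\ge c\|\mu\|$. As $H\subseteq Z$, the hypotheses of Theorem \ref{Tb} hold with a sufficiently large constant $A$. That theorem and \eqref{mass} give $\gamma(E)\le C\|\mu\|\le C\mu(G)\le C\gop(F)$.
\qed

\begin{thm}\label{semi}
Let $\ba\in\Ell$. Then
\[
\gamma[\ba](E)\approx\gamma_+[\ba](E)\approx\gop[\ba](E)
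\]
for all compact sets $E$. In particular, $\gamma[\ba](E)\le C\sum_j\gamma[\ba](E_j)$ whenever $E$ is covered by countably many compact sets $E_j$.
\end{thm}
\proof
By Lemma \ref{plus} it suffices to show that $\gamma\le C\gop$. We first prove that $\gamma(E)\le B\gop(E)$ for grid sets, by induction on the number of their cubes. Let $Q_i$, $E_i$ and $F$ be as in Lemma \ref{whit}. There are three cases.

If $\diam(4Q_i)\ge\diam E$ for some $i$, as happens when $E$ is a single cube, then
\[
\gamma(E)\le C\ell_i^d\le C\gop(F)\le C_2\gop(E)\,.
\]
If $\sum_i\gamma(E_i)\le C_1\gamma(E)$, then Lemmas \ref{whit} and \ref{main} give $\gamma(E)\le C_3\gop(E)$. Neither case uses the inductive hypothesis, and we set $B\equiv\max\{C_2,C_3\}$. In the remaining case each $E_i$ has fewer cubes than $E$, and
\[
\gamma(E)<\frac1{C_1}\sum_i\gamma(E_i)\le\frac B{C_1}\sum_i\gop(E_i)\le B\gop(E)\,.
\]

A nonempty compact set $E$ is the intersection of a decreasing sequence of grid sets $E^j$, and we have shown that $\gamma(E)\le C\gamma_+(E^j)$. A weak limit of positive measures admissible for the sets $E^j$ is admissible for $E$. Hence $\gamma_+(E^j)\to\gamma_+(E)$, and Lemma \ref{plus} completes the proof.
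\qed

\section{The removable sets}\label{sec:rem}

A compact set $E$ is \emph{removable} for $\bL[\ba]$ if the following holds for every open set $\mathcal O\supseteq E$. Every $U\in W^{2k-1,\infty}_{\mathrm{loc}}(\mathcal O)$ which solves $\bL[\ba]U=0$ in $\mathcal O\setminus E$ solves it in $\mathcal O$. For the Laplace operator this is removability for Lipschitz harmonic functions, and the corresponding capacity $\gamma$ is comparable to the Lipschitz harmonic capacity $\kappa$.

\begin{lem}\label{remov}
Let $\ba\in\Ell$. A compact set $E$ fails to be removable for $\bL[\ba]$ if and only if $\gamma[\ba](E)>0$. This is the case if and only if $E$ supports a nonzero $\mu\in\mathscr M$ with $\|K[\ba]\|_\mu<\infty$.
\end{lem}
\proof
The second equivalence follows from Theorem \ref{semi}. Let $U$ be as in the definition, with $u\equiv\bL[\ba]U\neq0$. We may take $U$ real. If $\chi\in C_c^\infty(\mathcal O)$ equals $1$ near $E$, then $\bL_0[\ba](\chi U)-u$ is bounded and compactly supported. Hence $K[\ba]*u$ is bounded. Choose $\psi$ with $\langle u,\psi\rangle\ne0$. Lemma \ref{loc}(ii), applied to multiples of $u$ and $\psi$, gives $\gamma[\ba](E)>0$.

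Conversely, if $\gamma[\ba](E)>0$, then Theorem \ref{semi} provides a nonzero positive admissible measure $\mu$. It belongs to $\mathscr M$ by Lemma \ref{loc}(i). By \eqref{rem} and the remarks after it, the potential $U\equiv S(\ba,\cdot)*\mu$ lies in $W^{2k-1,\infty}_{\mathrm{loc}}(\R^n)$, and $\bL[\ba]U=\mu$.
\qed

\medskip

We can now solve the Painlev\'e problem in the class $\mathscr G$. By Theorem \ref{class}, this covers all sufficiently high powers of any elliptic operator, as well as all operators close enough to one of these powers.

\begin{thm}\label{Pain}
Let $\ba\in\mathscr G(2k,n)$. For every compact set $E\subseteq\R^n$,
\[
\gamma[\ba](E)\approx\sup\bigl\{\|\mu\|:\ \mu\in\mathscr M,\ \operatorname{supp}\mu\subseteq E,\ J(\mu)+\Theta(\mu)\le1\bigr\}\approx\kappa(E)\,,
\]
with constants independent of $E$. In particular, $E$ is removable for $\bL[\ba]$ if and only if it supports no nonzero $\mu\in\mathscr M$ with $J(\mu)<\infty$.
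\end{thm}
\proof
Apply Theorem \ref{semi} and \eqref{geom} to $\ba$ and to the Laplace operator, and then use Lemma \ref{remov}.
\qed

\medskip

The next theorem concerns arbitrary operators.

\begin{thm}\label{Vit}
Let $E\subseteq\R^n$ be compact, with $\Hd(E)<\infty$. If $E$ is not purely unrectifiable, then $E$ is not removable for any $\bL[\ba]$ with $\ba\in\Ell$. If $E$ is purely unrectifiable, then the following statements hold.
\begin{enumerate}
\item[(i)] $E$ is removable for $\bL[\ba]$ whenever $\ba\in\mathscr G(2k,n)$.
\item[(ii)] For every $\ba\in\Ell$, the set $gE$ is removable for $\bL[\ba]$ for all $g\in SO(n)$ outside a set of Hausdorff dimension at most $\dim SO(n)-1$.
\item[(iii)] $E$ is removable for $\bL[\ba]$ for all $\ba\in\Ell$ outside a set of Hausdorff dimension at most $\dim\Ell-1$.
\end{enumerate}
\end{thm}
\proof
Let $\sigma\equiv\Hd|_E$. If $E$ is not purely unrectifiable, then the restriction $\mu$ of $\sigma$ to some Lipschitz graph is nonzero. It satisfies $\|R\|_\mu+\Theta(\mu)<\infty$, and the first assertion follows from \eqref{linear} and Lemma \ref{remov}.

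Now let $E$ be purely unrectifiable. Every $\mu\in\mathscr M$ supported in $E$ is absolutely continuous with respect to $\sigma$. Suppose that $\mu\neq0$ and $\|K\|_\mu<\infty$ for a family $K$. Taking a set on which the density of $\mu$ is bounded below, we find a Borel set $E'\subseteq E$ such that
\begin{equation}\label{piece}
\sigma(E')>0\,,\qquad\|K\|_{\sigma|_{E'}}+\Theta(\sigma|_{E'})<\infty\,.
\end{equation}
By Theorem \ref{NTV}(ii), condition \eqref{piece} is impossible if $K$ is determining. This proves (i).

For (ii) and (iii), let $(K_t)_{t\in X}$ be as in \eqref{fam}. This suffices for (iii), since $\ba$ and $-\ba$ have the same removable sets. For each exceptional parameter $t$, Lemma \ref{remov} gives a set $E_t$ which satisfies \eqref{piece} with $K=K_t$. It is enough to show that, for each $\delta>0$, the set $G$ of the exceptional $t$ with $\sigma(E_t)\ge\delta$ has a closure of dimension at most $\dim X-1$.

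Assume the contrary. By Frostman's lemma, the closure of $G$ carries a probability measure $\omega$ which vanishes on all thin sets. Choose probability measures $\omega_j$, each supported on a finite subset of $G$, which converge weakly to $\omega$. Let $D$ be the countable union of their supports. For $x\in E$ put $D_x\equiv\{t\in D:x\in E_t\}$. Then
\[
\int_E\omega_j(D_x)\,d\sigma(x)=\int\sigma(E_t)\,d\omega_j(t)\ge\delta\,.
\]
Since $\sigma$ is finite, Fatou's lemma shows that $\limsup_j\omega_j(D_x)>0$ for all $x$ in a set of positive $\sigma$-measure. For such $x$ the closure of $D_x$ has positive $\omega$-measure, so $D_x$ is not thin. By Proposition \ref{finite}, there is a finite set $D'\subseteq D_x$ such that $(K_t)_{t\in D'}$ is determining. Now $D$ has only countably many finite subsets. Hence $E'\equiv\bigcap_{t\in D'}E_t$ has positive measure for one such $D'$. Thus \eqref{piece} holds for a determining family, which is a contradiction.
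\qed

\section{The single layer potential on Ahlfors regular sets}\label{sec:sl}

Let $\Sigma$ be a compact Ahlfors regular set, and let $\sigma\equiv\Hd|_\Sigma$. We say that the single layer potential of $\bL[\ba]$ is \emph{bounded on} $\Sigma$ if the truncations of all the operators \eqref{sio}, with $\mu=\sigma$, are uniformly bounded on $L^2(\sigma)$.

\begin{thm}\label{DS}
If $\Sigma$ is uniformly rectifiable, then the single layer potential of $\bL[\ba]$ is bounded on $\Sigma$ for every $\ba\in\Ell$. If $\Sigma$ is not uniformly rectifiable, then the following statements hold.
\begin{enumerate}
\item[(i)] For no $\ba\in\mathscr G(2k,n)$ is it bounded on $\Sigma$.
\item[(ii)] For every $\ba\in\Ell$, the set of $g\in SO(n)$ such that it is bounded on $g\Sigma$ is thin.
\item[(iii)] The set of $\ba\in\Ep$ such that it is bounded on $\Sigma$ is thin.
\end{enumerate}
\end{thm}
\proof
By Theorems \ref{DTG} and \ref{NTV}(i), $\Sigma$ is uniformly rectifiable if and only if $J(\sigma)<\infty$. By Section \ref{sec:ker}, the potential is bounded on $g\Sigma$ if and only if $\|K[\ba]\circ g\|_\sigma<\infty$. The assertions now follow from \eqref{geom} and Theorem \ref{generic}(i).
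\qed

\medskip

We conclude with the dependence on the operator and on the support. The bi-Lipschitz maps from $\Sigma$ into $\R^n$ form an open subset $\mathscr A(\Sigma)$ of the Banach space of Lipschitz maps. For $\varphi\in\mathscr A(\Sigma)$ and $|\beta|=2k-1$ we set
\[
V_{\beta,\varepsilon}[\ba,\varphi]f(x)\equiv\int_{|x-y|>\varepsilon}(\partial^\beta S)(\ba,\varphi(x)-\varphi(y))f(y)\,d\sigma(y)\qquad\forall x\in\Sigma\,.
\]

\begin{thm}\label{analytic}
The following conditions are equivalent.
\begin{enumerate}
\item[(i)] $\Sigma$ is uniformly rectifiable.
\item[(ii)] For each $\beta$, the operators $V_{\beta,\varepsilon}[\ba,\varphi]$ have a weak limit as $\varepsilon\to0$, and this limit is a real analytic map from $\Ell\times\mathscr A(\Sigma)$ to the Banach space of bounded operators on $L^2(\sigma)$.
\item[(iii)] For one $\ba\in\Ell$, the single layer potential of $\bL[\ba]$ is bounded on $g\Sigma$ for a set of rotations $g$ of positive Haar measure.
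\end{enumerate}
\end{thm}
\proof
Condition (ii) implies (iii) by the uniform boundedness principle, and (iii) implies (i) by Theorem \ref{DS}(ii). Assume (i), and fix $(\ba_0,\varphi_0)$.

By joint analyticity and homogeneity there is $\delta>0$ such that $K_\beta[\ba](z)$ extends holomorphically to complex $\ba$ near $\ba_0$ and to the cone $|\mathrm{Im}\,z|<2\delta|\mathrm{Re}\,z|$. The extension is odd and homogeneous of degree $-d$. In \eqref{rem} we replace $|x|$ by $(z\cdot z)^{1/2}$. After decreasing $\delta$, we see that the remainder extends to the part of the cone where $|z|<1+\diam\varphi_0(\Sigma)$, and is $O(|z|^{1/2-d})$ there. Hence $V_{\beta,\varepsilon}$ is holomorphic on a complex neighborhood $\mathcal U$ of $(\ba_0,\varphi_0)$ which does not depend on $\varepsilon$. We take $\mathcal U$ so small that all differences $z=\varphi(x)-\varphi(y)$ satisfy $|\mathrm{Im}\,z|\le\delta|\mathrm{Re}\,z|$ and $|z|\approx|x-y|$.

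We claim that $V_{\beta,\varepsilon}$ is bounded on $\mathcal U$, uniformly in $\varepsilon$. For the remainder this follows from the Schur test. For the principal part, regard $\varphi$ as a map into $\mathbb C^n=\R^{2n}$. It is bi-Lipschitz with uniform constants. Thus $\varphi(\Sigma)$ is a $d$-dimensional uniformly rectifiable subset of $\R^{2n}$, also with uniform constants, and the image of $\sigma$ is comparable to $\Hd|_{\varphi(\Sigma)}$. Multiply $K_\beta[\ba](z)$ by a smooth function of $|\mathrm{Im}\,z|/|\mathrm{Re}\,z|$ which equals $1$ on $[0,\delta]$ and vanishes beyond $3\delta/2$. The product is a smooth odd homogeneous kernel on $\R^{2n}\setminus\{0\}$, with uniform bounds on its derivatives. By David's theorem, the truncations of such kernels are uniformly bounded on $L^2$ of uniformly rectifiable sets of any codimension (cf.~\cite{DS}). The truncations by $|x-y|$ and by $|\varphi(x)-\varphi(y)|$ differ only where $|x-y|\approx\varepsilon$, and there the Schur test applies. This proves the claim.

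For Lipschitz functions $f$ and $h$, the principal part of $\int h\,V_{\beta,\varepsilon}[\ba,\varphi]f\,d\sigma$ equals
\[
\frac12\iint_{|x-y|>\varepsilon}K_\beta[\ba](\varphi(x)-\varphi(y))\bigl(f(y)h(x)-f(x)h(y)\bigr)\,d\sigma(y)\,d\sigma(x)\,.
\]
The integrand is $O(|x-y|^{1-d})$, so the pairing converges uniformly on $\mathcal U$ as $\varepsilon\to0$. By the claim and by density, the same holds for all $f,h\in L^2(\sigma)$. The limit operator is therefore bounded on $\mathcal U$, and all its matrix coefficients are holomorphic. By Cauchy's formula it is holomorphic in the operator norm, which proves (ii).
\qed

\end{document}
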